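\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\para}{\par\medskip\refstepcounter{Theorem}\noindent\textbf{\theTheorem.}\ }

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
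\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\title{The $p$-curvature conjecture for the unitary part of a Gauss--Manin connection via Azumaya algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Katz proved Grothendieck's $p$-curvature conjecture for Gauss--Manin connections. For their direct summands it is open, and the difficulty lies in the summands with unitary monodromy. We prove the conjecture for the unitary part of every Gauss--Manin connection over a number field, with no hypothesis on the weight, the Hodge numbers or the motive of the fibres. It follows from a reciprocity law for the degrees of Hodge bundles. We obtain this law from the Azumaya algebra which quantizes the character variety of a curve at a root of unity.

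\section{Introduction}

\para Let $f:Z\to S$ be a smooth projective morphism over a number field $k\subset\C$, with $S$ smooth, quasi-projective and geometrically connected. The de Rham cohomology
\[H=R^if_*\Omega^\bullet_{Z/S}\]
carries the Gauss--Manin connection and the Hodge filtration. Modulo a place $v$ of residue characteristic $p$, the connection has a $p$-curvature, which measures the failure of $\nabla$ to commute with $p$-th powers. Grothendieck conjectured that a connection has finite monodromy when its $p$-curvature vanishes at almost all places. Katz compared the $p$-curvature of $H$ with the Kodaira--Spencer map and deduced the following.

\begin{Theorem}[\cite{Kat}]
If the $p$-curvature of $H$ vanishes at almost all places, then $H$ has finite monodromy.
\end{Theorem}

\para Katz's proof shows that the monodromy is unitary, and then uses the lattice of integral cohomology. A direct summand of $H$ need not contain a lattice. In particular the \emph{unitary part} $U\subseteq H_\C$, the sum of all subconnections with unitary monodromy, can have infinite monodromy. This happens already for families of curves \cite{CatDet}. The connection $U$ is defined over a finite extension of $k$.

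To treat summands one needs to know how the crystalline Frobenius permutes them as $p$ varies. Andr\'e \cite{And} proved the conjecture for summands when a motivic Galois group attached to the fibres is connected. This connectedness is expected, but it is open in general. Esnault and Groechenig \cite[Theorem 8.2]{EsnGro3} treat summands satisfying a rigidity condition relative to the other summands. Our main result needs no assumption of either kind.

\begin{Theorem}\label{thm:main}
Suppose that the unitary part $U$ of $H$ has infinite monodromy. Then there is a set of primes $p$ of positive density such that $U$ has non-zero $p$-curvature at some place above $p$. In particular, the $p$-curvature conjecture holds for $U$.

If the algebraic monodromy group of $H$ is connected, the same holds for the sum of the irreducible unitary summands of any given rank.
\end{Theorem}

\para\label{par:setting} We deduce the theorem from a reciprocity law. Standard reductions lead to the following situation. The base $S$ is open in a smooth projective curve $X$ of genus $g\geq3$, the algebraic monodromy group of $H$ is connected, and the local monodromies are unipotent. Fix $n\geq 2$. Let $(V_s)_{s\in\Sigma}$ be the distinct irreducible summands of $H_\C$ which have rank $n$ and extend to $X$. The monodromy group is semisimple, so they have trivial determinant.

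Each $V_s$ underlies a complex variation of Hodge structure, unique up to a shift. Its \emph{Hodge degree} is the integer
\[d(s)=\sum_a a\cdot\deg\gr^a V_s .\]
The Higgs bundle $\gr V_s$ is stable of degree $0$. Hence $d(s)\geq 0$, with equality exactly when $V_s$ is unitary. Once the $V_s$ are defined over $k$, Frobenius pull-back at almost every place $v$ induces a permutation $\pi_v$ of $\Sigma$. A priori the permutations at different places are unrelated, except through their cycle types.

\begin{Theorem}\label{thm:rec}
After enlarging $k$, there is a continuous action $*$ of $\Gal(\Qb/\Q)$ on $\Sigma$ with the following properties.
\begin{itemize}
\item[(1)] Let $\sigma\in\Gal(\Qb/\Q)$. For a set of primes $p$ of positive density there are a place $v\mid p$ and a permutation $\tau$ of $\Sigma$ such that, for every $s$, the mean of $d$ over the $\pi_v$-orbit of $s$ equals the mean of $d$ over the $\sigma$-orbit of $\tau(s)$.
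\item[(2)] The function $d$ is not identically zero on any $\Gal(\Qb/\Q)$-orbit.
\end{itemize}
\end{Theorem}

\para Hodge theory in characteristic $p$ is governed by the Azumaya algebra of differential operators. Splitting it near the zero section gives the theorem of Deligne and Illusie \cite{DelIll}, the correspondence of Ogus and Vologodsky \cite{OguVol}, and their logarithmic forms; see \cite{Hab}. That algebra sees one prime at a time. To compare different primes we use a second Azumaya algebra, and we use the fact that it does \emph{not} split.

The determinant of Frobenius obeys a reciprocity law by class field theory. Its valuation, however, records only the ranks of the Hodge bundles. We convert degrees into ranks as follows. Let $N$ be a large prime. By Ganev, Jordan and Safronov \cite{GJS}, quantization at an $N$-th root of unity gives an Azumaya algebra on the space of representations of $\pi_1(X)$. Its simple module at an irreducible local system $V$ produces local systems on the configuration spaces of $X$. By restriction we get a local system $M(V)$ on an auxiliary curve.

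We characterize these local systems by their behaviour as points collide (Theorem \ref{thm:unique}). It follows that $M$ respects Hodge structures, Frobenius structures and $\ell$-adic companions, although we do not know whether $M(V)$ comes from geometry. The Brauer class of the algebra then forces the Hodge numbers of $M(V)$ to remember the Hodge degree of $V$ modulo $N$ (Theorem \ref{thm:hodge}).

\para We do not prove the conjecture for every individual summand of $U$. Our reciprocity law is numerical, and it cannot distinguish two unitary summands of the same rank.

Several of the ideas have precedents. The passage from uniqueness to Hodge structures is Simpson's \cite{Sim}, and Godfard \cite{God} applied it to quantum representations. Letting Frobenius and companions permute a finite set of local systems is the method of \cite{EsnGro1,EsnGro2}. Recovering a classical representation from $N$-fold cables goes back to Bonahon and Wong \cite{BonWon}. The Kummer theory in Section \ref{sec:proof} is modelled on an argument of Khare \cite{Kha}. Related invariants modulo squares were studied by T.~Saito \cite{Sai} and by Abdurrahman and Venkatesh \cite{AbdVen}.

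\para Section \ref{sec:conn} recalls three operations on local systems, and Section \ref{sec:quantum} contains what we need about quantum groups. In Section \ref{sec:conf} we construct and characterize the local systems on configuration spaces. Their Hodge numbers are studied in Section \ref{sec:hodge}. Theorems \ref{thm:rec} and \ref{thm:main} are proved in Section \ref{sec:proof}.

\section{Background on local systems and Frobenius}\label{sec:conn}

In this section we recall the circle action, Frobenius pull-back and companions, together with their behaviour at the boundary. Varieties are smooth and quasi-projective. Local systems are quasi-unipotent at infinity, and we identify them with regular connections. We fix an odd prime $N$.

\para Let $t:T'\to\mathbb{A}^1$ be smooth and let $T=t^{-1}(0)$. For a local system $L$ on $T'\setminus T$, let $\psi_aL$ be the generalized $a$-eigenspace of the monodromy on the nearby cycles. It is a local system on $T$. A \emph{tangential operation} is a composite of functors of the following kinds, all defined over $\Qb$:
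\begin{itemize}
\item pull-back along a morphism of varieties;
\item $\psi_a$, for $a\in\mu_{2N}$;
\item tensor product with a rank one local system of order dividing $2N$.
\end{itemize}

\para\label{par:circle} A semisimple local system $L$ has a tame pure imaginary harmonic metric. Multiplying the Higgs field by $z\in S^1$ gives a semisimple local system $z\cdot L$. We use the following results of Simpson and Mochizuki (\cite{Sim}, \cite{Moc}; see also \cite[Section 9]{BBT}).

The operation $L\mapsto z\cdot L$ preserves rank, irreducibility and the conjugacy classes of local monodromy. It commutes with pull-back, with twists by characters of finite order, and with the graded pieces of $\psi_a$ for the monodromy filtration, which are again semisimple. Thus it commutes with tangential operations up to semisimplification. On a projective variety its fixed points are the complex variations of Hodge structure.

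\para\label{par:frob} Fix finitely many connections and tangential operations over $k$. Choose normal crossing compactifications and Deligne extensions, and spread them out. Let $v$ be a place of $k$ of sufficiently large residue characteristic $p$. Pull-backs along local lifts of the logarithmic absolute Frobenius glue by Taylor's formula \cite{Kato}. By formal GAGA we obtain from each connection $V$ a regular connection $F_v^*V$ over $k_v$. We view it as a local system by means of a $k$-embedding $k_v\subset \C$.

The functor $F_v^*$ is exact, commutes with tensor products and pull-backs, and multiplies residues by $p$. Nearby cycles are computed by restricting a logarithmic extension to $T$. Using lifts with $t\mapsto t^p$, we get $F_v^*\psi_a=\psi_{a^p}F_v^*$. Hence $(F_v^*)^j$ commutes with the given tangential operations whenever $p^j\equiv1 \bmod N$.

For an irreducible variation of Hodge structure $V$ on a projective curve, indexed so that its lowest Hodge piece is $\gr^0$, put
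\[h(V)=\sum_a a\cdot\rk\gr^aV,\qquad d(V)=\sum_a a\cdot\deg\gr^aV .\]
The next lemma is a form of Katz's formula; compare \cite{EsnGro2}.

\begin{Lemma}\label{lem:katz}
Let $V,V'$ be irreducible variations of Hodge structure on a projective curve, defined over $k$ as filtered connections, and fix integral models. For almost all $v$, if $F_v^*V\cong V'$, then:
\begin{itemize}
\item[(1)] the isomorphism can be chosen integral, with determinant of valuation $h(V)$ at every point;
\item[(2)] the $p$-curvature of $V'$ vanishes at $v$ if and only if $V$ is unitary.
\end{itemize}
\end{Lemma}

\begin{proof}
Put $\widetilde V=\sum_a p^{-a}\Fil^aV$. By Griffiths transversality, $F_v^*\widetilde V$ is a lattice in $F_v^*V$ stable under the connection. Its reduction is the inverse Cartier transform of the Higgs bundle $\gr V$ \cite{OguVol}. For large $p$ this Higgs bundle is stable modulo $v$. The inverse Cartier transform is an exact equivalence on nilpotent objects of level less than $p$, and it multiplies degrees by $p$. So the reduction of $F_v^*\widetilde V$ is a stable connection of degree $0$. The reduction of $V'$ is also stable of degree $0$ for large $p$.

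Scale the isomorphism so that it gives a map $F_v^*\widetilde V\to V'$ of lattices which is non-zero modulo $p$. By stability this map is an isomorphism, which proves (1). The $p$-curvature of an inverse Cartier transform is, up to sign, the Frobenius pull-back of the Higgs field. For large $p$ it vanishes exactly when the Higgs field of $V$ vanishes in characteristic $0$. This proves (2).
\end{proof}

\para\label{par:comp} Assume $\mu_{2N}\subset k$, and let $f$ be the residue degree of $v$. An isomorphism $(F_v^*)^fV\cong V$ makes $V$ an overconvergent $F$-isocrystal on the reduction. Fix $\ell\neq p$ and an isomorphism $\iota:\overline{k_v}\to\Qb_\ell$. We use the following results on companions (\cite{Abe}, \cite{AbeEsn}, \cite{Ked2}).
\begin{itemize}
\item An overconvergent $F$-isocrystal has a companion: a semisimple lisse Weil $\Qb_\ell$-sheaf with the same Frobenius characteristic polynomials under $\iota$.
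\item The geometrically irreducible constituents of companions correspond bijectively. The bijection respects multiplicities, ranks, the action of Frobenius, and the property of being unramified along a boundary divisor.
\item On a curve, the local Weil representations of companions at a boundary point have the same semisimplification.
\item An irreducible object with determinant of finite order is pure of weight $0$. Its Frobenius polynomials have coefficients in one number field, and their roots are units away from $p$.
\end{itemize}

By the third statement the companion of $V$ is tame. Through the specialization map on fundamental groups it gives a $\Qb_\ell$-local system $V^\iota$ on the complex variety. Apply the same statement to curves transverse to $T$, with uniformizer $t$. It shows that $\psi_a$ and $\psi_{\iota(a)}$ take companions to companions. Hence, for almost all $v$, the operation $V\mapsto V^\iota$ commutes with the given tangential operations up to semisimplification.

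\section{Background on quantum groups at roots of unity}\label{sec:quantum}

In this section we recall the moduli algebra of a punctured surface and prove two lemmas about it. Let $G=\mathrm{SL}_n$, and let $N>n(n+1)$ be a prime with $N\equiv1\bmod n$. Fix a primitive $N$-th root of unity $\zeta$ and put $q=\zeta^n$. Let $X$ be a smooth projective curve over $\Qb$ of genus $g\geq3$, and let $X^\circ=X\setminus\{x_0\}$. We fix a framing of the surface $X^\circ(\C)$.

\para Let $\sC$ be the ribbon category of locally finite modules of type $1$ over Lusztig's quantum group of $G$ at $q$. It is graded by the class of the weights in $\Z/n$. Let $E$ be the vector representation, which has class $1$. Let $\fu$ be the small quantum group. The following facts are standard (\cite{APW}, \cite{ArkGai}, \cite{DPS}, \cite{Har}).

\begin{itemize}
\item[(Q1)] The quantum Frobenius is a tensor functor $\Fr:\mathrm{Rep}\,G\to\sC$. Its image braids trivially with all objects. Modules over $\Fr\cO(G)$ in $\sC$ are the same as $\fu$-modules. The only one-dimensional $\fu$-module is the trivial one.
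\item[(Q2)] The tilting modules are the summands of finite sums of powers $E^{\otimes m}$. They are determined by their characters. There are enough finite-dimensional projectives, and these are tilting. Projectives and injectives coincide. Every indecomposable projective $\fu$-module is the restriction of a projective of $\sC$.
\item[(Q3)] The braiding on $E\otimes E$ satisfies $(\sigma-\zeta^{n-1})(\sigma+\zeta^{-n-1})=0$. The algebra $\End(E^{\otimes m})$ is the quotient of the corresponding Hecke algebra by the antisymmetrizer on $n+1$ strands.
\end{itemize}

For $j\leq n$ the antisymmetrizer cuts out a summand $\Lambda^j$ of $E^{\otimes j}$, and $\Lambda^n\cong\one$. For a sequence $\kappa=(\kappa_1,\kappa_2,\dots)$ with $1\le\kappa_i\leq n$, put $\Lambda^\kappa=\bigotimes\Lambda^{\kappa_i}$ and $|\kappa|=\sum\kappa_i$. The character of $\Fr E$ is the $N$-th power sum. Newton's identities give integers $c_\kappa$ with
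\begin{equation}\label{eq:newton}
[\Fr E]=\sum_{|\kappa|=N}c_\kappa[\Lambda^\kappa]\quad\text{in }K_0(\sC).
\end{equation}
Tensoring with $\Fr E$ raises the class by $1$. Hence, by (Q2), every class contains a non-zero finite-dimensional projective which is free over $\fu$.

\para The \emph{moduli algebra} $\sA$ of $X^\circ$ is an algebra in $\sC$, isomorphic as an object to $\cO_q(G)^{\otimes 2g}$. We use the following description of it (\cite{Ale}, \cite{BBJ1}, \cite{BBJ2}, \cite[Theorem 1.1]{GJS}).

\begin{itemize}
\item[(A1)] Let $\sN$ be an $\sA$-module in $\sC$. Coloured framed tangles in $X^\circ\times[0,1]$ act on the spaces $\Hom(\one,\sN\otimes T_1\otimes\dots\otimes T_m)$. The action is natural in the $T_i$, and tensor products correspond to cabling. The algebra $\sA$ is generated by the matrix coefficients of the holonomies of $E$ along $2g$ standard loops, subject to the reflection, exchange and determinant relations. In other words, an $\sA$-module structure on $\sN$ consists of $2g$ automorphisms of $\sN\otimes E$ with two properties. Together with the braiding they satisfy the relations of the two-strand braid group of $X^\circ$, and their $n$-fold cables act trivially on $\sN\otimes\Lambda^n$.
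\item[(A2)] The holonomies of $\Fr E$ generate a central subalgebra $\cO(G^{2g})$, over which $\sA$ is finite. Let $\mu:G^{2g}\to G$ be the product of commutators. Then $\sA$ is Azumaya on a neighbourhood of $\mu^{-1}(1)=\Hom(\pi_1X,G)$.
\item[(A3)] There is a quantum moment map $\cO_q(G)\to\sA$ extending $\mu^*$. The fibre of $\cO_q(G)$ at $1\in G$ is $\fu$. For $\rho\in\mu^{-1}(1)$, the resulting map $\fu\to\sA_\rho$ makes the action of $\fu$ on the fibre $\sA_\rho$ inner. If $\fu$ acts on a module through this map, then the braid group actions in (A1) extend to framed configurations on the closed surface $X$.
\end{itemize}

The results of \cite{GJS} apply to $\mathrm{GL}_n$. They pass to $\mathrm{SL}_n$ because $N$ is prime to $n$: the pull-back of the $\mathrm{GL}_n$ algebra to $(\mathrm{SL}_n\times\mathbb{G}_m)^{2g}$ is the tensor product of $\sA$ with a quantum torus.

\para\label{par:simple} For $\rho\in\mu^{-1}(1)$, let $\sU_\rho$ be the simple $\sA_\rho$-module, with $\fu$ acting through (A3). The $\fu$-equivariant $\sA_\rho$-modules are the modules $\sU_\rho\otimes L$, where $L$ is a $\fu$-module.

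Suppose that $\rho$ is irreducible. Its conjugation orbit is closed, and its stabilizer is the centre of $G$. By (Q1), restriction to $\rho$ identifies the $\sA$-modules in $\sC$ of a fixed class, supported on this reduced orbit, with the $\fu$-equivariant $\sA_\rho$-modules. We write $\sN_{\rho,L}$ for the module corresponding to $\sU_\rho\otimes L$. For $T$ of the opposite class,
\begin{equation}\label{eq:hom}
\Hom(\one,\sN_{\rho,L}\otimes T)=(\sU_\rho\otimes L\otimes T)^{\fu}.
\end{equation}

\begin{Lemma}\label{lem:proj}
If $\rho\in\mu^{-1}(1)$ is irreducible, then $\sU_\rho$ is a projective $\fu$-module.
\end{Lemma}

\begin{proof}
Let $\widehat\cO$ and $\widehat\cO_q$ be the completions of $\cO(G)$ and $\cO_q(G)$ at $1\in G$. The algebra $\widehat\cO_q$ is a completion of the De Concini--Kac quantum group. It is finite free over $\widehat\cO$ and has finite global dimension \cite{BroGoo}.

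The map $\mu$ is smooth at $\rho$, so it has a formal section through $\rho$. Restricting $\sA$ to this section gives an $\widehat\cO_q$-module which is finite free over $\widehat\cO$. A finite projective resolution of it splits over $\widehat\cO$. It therefore reduces to a finite projective resolution of $\sA_\rho$ over $\fu$. Since $\fu$ is self-injective, $\sA_\rho$ is projective. So is its summand $\sU_\rho$.
\end{proof}

\begin{Lemma}\label{lem:brauer}
Map $\mathbb{G}_m^2$ to $\Hom(\pi_1X,G)$ by applying a coroot on the two loops of the first handle, and sending the other loops to $1$. The pull-back of $\sA$ has order $N$ in the Brauer group of $\mathbb{G}_m^2$.
\end{Lemma}

\begin{proof}
Let $D\subset G$ be the diagonal torus. Over $D^{2g}$ the algebra $\sA$ is $\Z$-graded by a regular dominant coweight. Locally $\sU$ inherits a grading, unique up to a shift. Let $\sU^+$ and $\sU^-$ be its top and bottom pieces. Then $\End(\sU^+)$ is an Azumaya algebra on $D^{2g}$ with the same Brauer class as $\sA$.

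Let $\Delta(\omega)$ be the Weyl module of highest weight $\omega$. The holonomies preserve the top degree part of $\sU\otimes\Delta(\omega)\otimes\Delta(\omega')$. This part is a copy of $\sU^+$, and on it the braiding reduces to the scalar $q^{(\omega,\omega')}$. So the highest weight coefficients of the holonomies act on $\sU^+$ with the relations of the moduli algebra $\sA_D$ of the torus. The map from $\Delta(N\omega)$ onto the Frobenius twist of the $G$-module of highest weight $\omega$ shows that this action extends that of $\cO(D^{2g})$. The same argument applies to $\sU^-$.

The algebra $\sA_D$ is a quantum torus, Azumaya of degree $N^{g(n-1)}$ over $D^{2g}$. Hence this number divides $\rk\sU^+$ and $\rk \sU^-$. Their product is the rank of the top degree part of $\sA$. At the trivial representation $\sA$ is $\fu^{\otimes 2g}$ as a graded space, so this product is $N^{2g(n-1)}$. Therefore $\sA_D\cong\End(\sU^+)$.

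A coroot has square length $2$. So on our two-dimensional torus, with coordinates $x,y$, the class of $\sA_D$ is a prime-to-$N$ multiple of the class of the cyclic algebra $(x,y)_N$. That class has order $N$.
\end{proof}

\section{Local systems on configuration spaces}\label{sec:conf}

In this section we attach to an irreducible $G$-local system $V$ on $X$ a sequence of local systems on configuration spaces. We characterize the sequence by tangential operations, and conclude that it is compatible with the three operations of Section \ref{sec:conn}.

\para Let $Y_m$ be the space of unordered $m$-tuples of distinct points of $X^\circ$, and let $B_m=\pi_1(Y_m)$. Let $\rho$ be the monodromy of $V$. For finite-dimensional $T\in\sC$ put
\[M^V(T)=(\sU_\rho\otimes T)^{\fu},\qquad M_m(V)=M^V(E^{\otimes m}).\]
By (A1), $M_m(V)$ is a representation of $B_m$. By Lemma \ref{lem:proj} the functor $M^V$ is exact. By the same lemma the spaces $M^V(T)$ form a vector bundle wherever $\sA$ is split. The space of irreducible representations is connected, so $r(T)=\dim M^V(T)$ does not depend on $V$.

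By (Q2), $r(E^{\otimes m})>0$ for large $m$. Fix $m_1\equiv1\bmod n$ with $m_1>N$ and $r(E^{\otimes(m_1-n)})>0$. From now on $m$ ranges over the integers $m\geq m_1$ with $m\equiv1\bmod n$. We write $\varepsilon$ for the antisymmetrizer on the last $n$ strands.

\begin{Lemma}\label{lem:irr}
The representation $M_m(V)$ of $B_m$ is irreducible.
\end{Lemma}

\begin{proof}
We first show that oriented tangles coloured by $E$ span $\End M_m(V)$. Let $\bar\sA$ be the restriction of $\sA$ to the orbit of $\rho$, and let $T$ be the dual of $E^{\otimes m}$. By \eqref{eq:hom} and Lemma \ref{lem:proj}, the free module $\bar\sA\otimes T$ is projective among $\bar\sA$-modules in $\sC$. The space $M_m(V)$ consists of the maps from it to the simple module $\sN_{\rho,\one}$. Hence
\[\Hom_\sC(T,\bar\sA\otimes T)\longrightarrow\End M_m(V)\]
is onto.

The $\fu$-module $\sA_\rho=\End(\sU_\rho)$ is injective. So $\bar\sA$ is injective in $\sC$, and hence projective. By (A1) it is a quotient of a sum of objects $(E^*\otimes E)^{\otimes j}$, and this surjection splits. Thus every endomorphism of $M_m(V)$ is a combination of tangles with a single coupon. After bending strands, the coupon lies in some $\End(E^{\otimes j})$. By (Q3) it is a combination of braids. This proves the claim.

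Let $B$ be the image of $\C[B_m]$ in $\End M_m(V)$. Draw a tangle so that the disc containing its lower endpoints meets only the initial segments of the $m$ strands. By the Hecke relation, we may change crossings modulo diagrams with fewer crossings. We choose the crossings so that the open strands form a braid, and so that the closed components lie below it in separate layers, each ascending from a base point. By induction every tangle is a combination of products
\[b\,W(\delta_1)\cdots W(\delta_j),\]
where $b\in B_m$ and $W(\delta)$ is the ascending knot over a loop $\delta$ that avoids the disc.

The operator $W(\delta)$ commutes with $\varepsilon$. Let $\delta'\in B_m$ move the last point along $\delta$. Since $\Lambda^n\cong\one$, we may compute $\varepsilon\delta'\varepsilon$ by closing up the last $n$ strands. The partial trace of $\varepsilon$ over $n-1$ strands is the non-zero scalar $[n]_q^{-1}$. Hence $W(\delta)\varepsilon$ is a multiple of $\varepsilon\delta'\varepsilon$.

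It follows that $\End (M_m(V))\,\varepsilon\subseteq B$. Symmetrically, $\varepsilon\End (M_m(V))\subseteq B$. By the choice of $m_1$, the idempotent $\varepsilon$ is non-zero on $M_m(V)$. So it generates the matrix algebra as a two-sided ideal, and $B=\End M_m(V)$.
\end{proof}

\para Suppose that $M_m$ is a representation of $B_m$ in which the half twists satisfy the Hecke relation of (Q3). Let $|\kappa|=N$ and $|\nu|=m-N$. Divide the points into consecutive groups of sizes $\kappa_1,\kappa_2,\dots,\nu_1,\nu_2,\dots$ and apply the antisymmetrizer of each group. Now let the first $N$ points move together while the others stay fixed. We obtain a local system $M(\kappa;\nu)$ on the complement of a finite set in $X$.

\begin{Definition}\label{def:system}
A \emph{system over $V$} is a sequence of representations $M_m$ of $B_m$, of dimension $r(E^{\otimes m})$, satisfying the following conditions.
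\begin{itemize}
\item[(S1)] The half twists satisfy the Hecke relation.
\item[(S2)] The antisymmetrizer on $n+1$ strands acts as zero.
\item[(S3)] View $\varepsilon M_{m+n}$ as a local system on the configurations of $m$ points and one cluster of $n$ points. It is isomorphic to the pull-back of $M_m$ under the map forgetting the cluster.
\item[(S4)] For every $\nu$ we have $\sum_\kappa c_\kappa[M(\kappa;\nu)]=r(\Lambda^\nu)[V]$ in the Grothendieck group of local systems.
\end{itemize}
\end{Definition}

\begin{Theorem}\label{thm:unique}
The sequence $M_m(V)$ is a system over $V$. Every system $(M_m)$ over $V$ satisfies $M_m\cong M_m(V)$ for all $m$.
\end{Theorem}

\begin{proof}
For $M_m(V)$, conditions (S1)--(S3) follow from (Q3) and $\Lambda^n\cong\one$. By (A2) we have $M^V(\Fr E\otimes T)=V\otimes M^V(T)$, compatibly with the holonomy of the first factor. Then (S4) follows from \eqref{eq:newton} and the exactness of $M^V$.

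Now let $(M_m)$ be any system over $V$.

\emph{Step 1: an object of $\sC$.} By (S1), (S2) and (Q3), $M_m$ is a module over $\End(E^{\otimes m})$. By (S3) these modules are compatible with the identifications $E^{\otimes m}=\varepsilon E^{\otimes(m+n)}$. So $E^{\otimes m}\mapsto M_m$ extends to an additive functor $M$ on the tilting modules of class $1$. There are enough projectives. Hence there is an object $\sN\in\sC$ of class $-1$ with
\[\Hom(\one,\sN\otimes P)=M(P),\]
naturally in the finite-dimensional projectives $P$ of class $1$.

\emph{Step 2: a module structure.} Consider a braid moving the first point along a standard loop. It commutes with the half twists of the other points and with the isomorphisms of (S3). It therefore acts on $M(E\otimes P)$ naturally in the projective $P$ of class $0$. This gives an automorphism of $\sN\otimes E$.

These automorphisms satisfy the two-strand braid relations, as we see on the spaces $M(E\otimes E\otimes P)$. Their $n$-fold cables act trivially on $\sN\otimes\Lambda^n$ by (S3). By (A1), $\sN$ is an $\sA$-module.

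Yoneda's lemma gives maps
\begin{equation}\label{eq:yoneda}
M_m\longrightarrow\Hom(\one,\sN\otimes E^{\otimes m}),
\end{equation}
which are bijective on the parts corresponding to projective summands. They are $B_m$-equivariant. For half twists this is naturality. For motions of the first point it is checked after embedding $E^{\otimes(m-1)}$ in a projective.

\emph{Step 3: the module is $\sN_{\rho,\one}$.} Let $P$ be a finite-dimensional projective of class $0$. By (Q2), it is an integral combination of the $\Lambda^\nu$ in the split Grothendieck group. The functor $T\mapsto\Hom(\one,\sN\otimes T\otimes P)$ is exact. So (S4) and \eqref{eq:newton} show that the representation
\[J_P(\sN)=\Hom(\one,\sN\otimes\Fr E\otimes P)\]
of $\pi_1(X^\circ)$ has semisimplification $\rho^{\oplus r(P)}$.

The functor $J_P$ is exact. Let $\sN'$ be a simple subquotient of $\sN$. It is finite over $\cO(G^{2g})$ and is supported on a reduced closed orbit, say that of $\rho'$. By (A2), $J_P(\sN')$ is a subrepresentation of a sum of copies of $\rho'$. It is non-zero for some $P$. So $\rho$ is a constituent of $\rho'$, and comparing ranks gives $\rho'\cong\rho$. Thus $\sN'=\sN_{\rho,L}$ for a simple $\fu$-module $L$.

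Take $P$ non-zero and free over $\fu$. By \eqref{eq:hom}, $\dim J_P(\sN_{\rho,L})=n\,r(P)\dim L$, whereas $\dim J_P(\sN)=n\,r(P)>0$. Therefore $\sN$ is simple and $\dim L=1$. Hence $\sN=\sN_{\rho,\one}$.

\emph{Step 4.} The target of \eqref{eq:yoneda} is now $M_m(V)$, and the map is non-zero for large $m$. It is then onto by Lemma \ref{lem:irr}, and bijective because the dimensions agree. The remaining $m$ follow from (S3).
\end{proof}

\para\label{par:trunc} We also need a finite version. \emph{Suppose that $\rho$ is defined over $\Qb$. For every $m'$ there is $m''$ with the following property. If representations $M_m$, $m\leq m''$, satisfy those conditions of Definition \ref{def:system} which involve only them, then $M_m\cong M_m(V)$ for $m\leq m'$.}

Indeed, the groups are finitely presented and the dimensions are prescribed. So each condition is first order in the matrix entries, and so is the failure of the conclusion. If there were counterexamples for all $m''$, their ultraproduct would contradict Theorem \ref{thm:unique} over an ultrapower of $\C$. That field is isomorphic to $\C$ over $\Qb$.

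\para\label{par:tang} Conditions (S2)--(S4) can be expressed by tangential operations. For $j\leq n+1$ the Hecke algebra on $j$ strands is semisimple. The full twist acts on its irreducible representations by a constant times $q^{2c}$, where $c$ is the sum of the contents of the partition. Since $N>n(n+1)$, the eigenvalue $a_j\in\mu_{2N}$ on the sign representation occurs on no other.

Choose a rational function $z$ on $X$, and work where it is an \'etale coordinate. Replace a point $x$ by the $j$ nearby points with coordinates $z(x)+t,\dots,z(x)+jt$. This defines a morphism on an \'etale neighbourhood of $t=0$, with that divisor removed. Pull-back followed by $\psi_{a_j}$ computes the image of the antisymmetrizer. The result differs from the one defined with our framing by a rank one local system of order dividing $2N$, which does not depend on the representation.

Iterating this construction expresses (S2) and (S3). For (S4) we finally let the first groups collide, and sum over all eigenvalues. These lie in $\mu_{2N}$ by the Hecke relation.

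\para\label{par:curve} By (A3), a loop of one point around $x_0$ acts on $M_m(V)$ by a scalar in $\mu_{2N}$. The half twists have order dividing $2N$, and the eigenvalues of all full twists are roots of unity. So $M_m(V)$ is quasi-unipotent at infinity.

Take a general complete intersection curve in $\mathrm{Sym}^mX$. Let $C_m$ be a cyclic cover of it of degree $2N$, totally ramified at all points outside $Y_m$ and at one point of $Y_m$. The fundamental group of the part of $C_m$ over $Y_m$ surjects onto $B_m$. Hence every $M_m(V)$ pulls back to an irreducible local system on the smooth \emph{projective} curve $C_m$. We put
\[C=C_{m_1},\qquad M(V)=M_{m_1}(V)|_C,\qquad R=\rk M(V).\]
If the monodromy of $V$ is defined over $\Qb$, then so is that of $M(V)$. For an embedding $\lambda:\Qb\to\Qb_\ell$ we write $V_\lambda$ and $M(V)_\lambda$ for the resulting $\Qb_\ell$-local systems.

\begin{Proposition}\label{prop:funct}
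We have $z\cdot M(V)\cong M(z\cdot V)$ for all $z\in S^1$. If $V$ is defined over $\Qb$ as a connection, then so is $M(V)$.

Let $V,V'$ be defined over $\Qb$ both as connections and as local systems. For $k$ large enough and almost all places $v$ of $k$, of degree $f$ over $p$, the following hold.
\begin{itemize}
\item[(1)] If $j\leq f$, $p^j\equiv1\bmod N$ and $(F_v^*)^jV\cong V'$, then $(F_v^*)^jM(V)\cong M(V')$.
\item[(2)] Suppose that $(F_v^*)^fV\cong V$. Let $\ell\ne p$ be any prime, and let $\iota$ and $\lambda$ agree on $\mu_N$. If $V^\iota\cong V'_\lambda$, then $M(V)^\iota\cong M(V')_\lambda$.
\end{itemize}
\end{Proposition}

\begin{proof}
By \ref{par:circle} and \ref{par:tang}, the sequence $z\cdot M_m(V)$ satisfies the conditions for a system over $z\cdot V$, with (S3) holding up to semisimplification. Its terms are irreducible, so (S3) holds as stated. Theorem \ref{thm:unique} gives the first assertion.

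The group $\mathrm{Aut}(\C/\Qb)$ acts on regular connections and commutes with tangential operations. If it fixes $V$, it therefore fixes the isomorphism class of $M_m(V)$. So this connection descends to $\Qb$.

Apply \ref{par:trunc} to $V'$ twice, first with $m'=m_1$ to get $m_2$, and then with $m'=m_2$ to get $m_3$. We may take the same numbers for $V$. Only finitely many connections and tangential operations occur up to level $m_3$. Choose $k\supset\mu_{2N}$ over which they are all defined.

In the situation of (1), \ref{par:frob} shows that $(F_v^*)^jM_m(V)$, $m\leq m_3$, satisfies the conditions for a system over $V'$. Hence $(F_v^*)^jM_m(V)\cong M_m(V')$ for $m\leq m_2$. This proves (1).

In the situation of (2) we have $p^f\equiv 1\bmod N$. By what we just proved, $M_m(V)$ is an overconvergent $F$-isocrystal for $m\leq m_2$. Its pull-back to the projective curve $C_m$ is geometrically irreducible by rigid GAGA. So $M_m(V)^\iota$ is irreducible and is unramified on $C_m$. In particular its half twists are semisimple, and (S1) holds. The other conditions for a system over $V'_\lambda$ hold up to level $m_2$ by \ref{par:comp} and \ref{par:tang}. Here irreducibility again gives (S3) as stated. By the choice of $m_2$, we get $M_{m_1}(V)^\iota\cong M_{m_1}(V')_\lambda$.
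\end{proof}

\section{The Brauer class and Hodge numbers}\label{sec:hodge}

In this section we relate the Hodge numbers of $M(V)$ to the Hodge degree of $V$. Let $Q$ be the largest power of $N$ dividing $R$.

\begin{Theorem}\label{thm:hodge}
There are $\gamma,b\in\Z/Q$, with $\gamma\neq0$, having the following property. If an irreducible $G$-local system $V$ on $X$ underlies a complex variation of Hodge structure, then so does $M(V)$, and
\[h(M(V))\equiv\gamma\,d(V)+b \pmod Q.\]
\end{Theorem}

\begin{proof}
Let $\sM_X$ be the moduli space of irreducible $G$-local systems on $X$, and $\sM_C$ that of irreducible rank $R$ local systems on $C$. We identify them with moduli spaces of stable Higgs bundles. The map $M:\sM_X\to\sM_C$ is continuous, because it comes from an algebraic family of representations. It is $S^1$-equivariant by Proposition \ref{prop:funct}. In particular it takes variations of Hodge structure to variations of Hodge structure.

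The fibres at a point of $C$ form a universal projective bundle on $\sM_C$, which is $S^1$-equivariant. Its obstruction class lies in $H^2_{S^1}(\sM_C,\Z/R)$. At a fixed point, $S^1$ acts on the $a$-th Hodge piece with weight $a$. So the class restricts there to the sum of the weights, which is $h$, in $H^2(BS^1,\Z/R)=\Z/R$. Let
\[w\in H^2_{S^1}(\sM_X,\Z/Q)\]
be its pull-back under $M$, reduced modulo $Q$.

Next we describe this group. Let $\mathcal{B}$ be the moduli space of stable bundles of rank $n$ and trivial determinant on $X$. Since $g\geq3$, the complement of $T^*\mathcal{B}$ in $\sM_X$ has codimension at least $2$ \cite{Fal}. The variety $\mathcal{B}$ has only constant units. Its Picard group is $\Z$, and its canonical class is $2n$ times a generator \cite{DreNar}. Its Brauer group is $\Z/n$ \cite{BBGN}. By the Kummer sequence, $H^1(\sM_X,\Z/Q)=0$, and $H^2(\sM_X,\Z/Q)$ is free of rank one on the first Chern class of
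\[\mathcal{L}=\det R\Gamma(X,\mathcal{E}nd\,\mathcal{E}),\]
where $\mathcal{E}$ is the bundle underlying the Higgs bundle. The line bundle $\mathcal{L}$ is equivariant. Hence
\[w=\gamma_0\,c_1^{S^1}(\mathcal{L})+b\,\xi\]
for some $\gamma_0,b\in\Z/Q$, where $\xi$ generates $H^2(BS^1)$. At a fixed point $V$ the weight of $\mathcal{L}$ is
\[\sum_{a,a'}(a-a')\,\chi\big(X,\mathcal{H}om(\gr^{a'}V,\gr^aV)\big)=2n\,d(V).\]
This gives the congruence, with $\gamma=2n\gamma_0$.

It remains to show that $w$ is non-zero in ordinary cohomology. Topologically the universal projective bundle is the projectivized fibre of the local system. Pull it back to the space of irreducible representations of $\pi_1X$. It becomes $\mathbb{P}\big((\sU\otimes E^{\otimes m_1})^\fu\big)$, which has the same Brauer class as $\sA$.

Modify the map of Lemma \ref{lem:brauer} by using a fixed irreducible representation of the genus $g-1$ surface group on the other handles. We get a map from $\mathbb{G}_m^2$ to irreducible representations. It is homotopic to the original map inside $\Hom(\pi_1X,G)$, because the space of representations of the genus $g-1$ surface group in $G$ is connected. The Brauer group of $\mathbb{G}_m^2$ is $H^2(\mathbb{G}_m^2,\Q/\Z)$, so the Brauer class of a projective bundle there is its topological obstruction class. By Lemma \ref{lem:brauer} this class has order $N$. Thus $N\mid R$ and $\gamma_0\neq0$.
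\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

In this section we apply class field theory to the determinants of Frobenius on the $M(V_s)$. We work in the situation of \ref{par:setting} until the last proof.

\para\label{par:perm} The $V_s$ are defined over $\Qb$, both as connections and as local systems. Enlarge $k$ so that all irreducible summands of $H$ are defined over it. For almost all $v$ the crystalline Frobenius gives $F_v^*H\cong H$. So $F_v^*$ permutes the irreducible summands, preserving ranks and the vanishing of residues. This defines $\pi_v$:
\[F_v^*V_s\cong V_{\pi_v(s)}.\]

The $F$-isocrystal $H$ and the sheaf $R^if_*\Q_\ell$ have the same Frobenius polynomials, with rational coefficients \cite{KatMes}. The residues of $H$ are nilpotent, so its constituents as an overconvergent isocrystal are its constituents as a connection \cite{Ked1}. Fix a prime $\ell_0$, and enlarge $k$ so that its Galois group fixes every geometric constituent of $R^if_*\Qb_{\ell_0}$. By \ref{par:comp}, $\pi_v^f=1$ for almost all $v$, where $f$ now denotes the residue degree of $v$. Thus each $V_s$ is an $F$-isocrystal on $X_{\F_v}$. Moreover, for all $\ell\neq p$, $\iota$ and $\lambda$, there is a permutation $\tau$ of $\Sigma$ with
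\begin{equation}\label{eq:tau}
V_s^\iota\cong (V_{\tau(s)})_\lambda\quad\text{for all }s .
\end{equation}
We make no assumption on how $\tau$ depends on $v$, $\iota$ and $\lambda$.

Let $K$ be a finite Galois extension of $\Q$ over which the monodromy representations of all the $V_s$ are defined.

\para\label{par:star} Let $v'$ be a place of degree one, over a large prime $p'$, and fix $\Qb\subset\overline{k_{v'}}$ over $k$. Normalize the $F$-isocrystals $V_s$ at $v'$ to have determinant of finite order. Let $\sigma\in\Gal(\Qb/\Q)$. Apply \eqref{eq:tau} to two isomorphisms $\iota$ which differ by $\sigma$ on $\Qb$. We find a unique element $\sigma*s\in\Sigma$ such that, up to a constant twist, the Frobenius polynomials of $V_{\sigma*s}$ are the $\sigma$-conjugates of those of $V_s$. This defines a continuous action on $\Sigma$.

\begin{Lemma}\label{lem:star}
The action $*$ factors through $\Gal(K/\Q)$. The function $d$ is not identically zero on any orbit.
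\end{Lemma}

\begin{proof}
If $\ell\ne p'$ splits completely in $K$, then each $(V_s)_\lambda$ is defined over $\Q_\ell$. By \eqref{eq:tau}, the decomposition groups above $\ell$ then act trivially on $\Sigma$. The first claim follows from Chebotarev's theorem.

Suppose that $d$ vanishes on the orbit of $s$. By Lemma \ref{lem:katz}(1), every $V_{\sigma*s}$ is unit-root. So the Frobenius eigenvalues of $V_s$ are units at all places above $p'$. By \ref{par:comp} they are units at the other finite places, have absolute value $1$ at the infinite places, and have bounded degree. They are therefore roots of unity of bounded order.

A unit-root $F$-isocrystal corresponds to a $p'$-adic representation of the fundamental group \cite{Cre}. Ours is irreducible and has finitely many traces, so it has finite image (compare \cite{Kos}). Thus $V_s$ is trivialized by a finite \'etale cover of the reduction of $X$. The cover lifts to characteristic $0$, so the connection $V_s$ has finite monodromy. This is impossible, since its monodromy group is connected and it is irreducible of rank $n\geq2$.
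\end{proof}

\para\label{par:choices} We now make our choices. Take a prime $N\equiv1\bmod n$, unramified in $K$, with
\[N>\max\big\{\,n(n+1),\ [K:\Q],\ (|\Sigma|!)^2,\ |\Sigma|^2\max_s d(s)\,\big\}.\]
Sections \ref{sec:conf} and \ref{sec:hodge} give a curve $C$, integers $R$ and $Q$, and variations of Hodge structure $M_s=M(V_s)$ on $C$. Put $h(s)=h(M_s)$. Their Hodge filtrations are the unique Griffiths transverse filtrations with stable graded Higgs bundle, up to a shift, so they are defined over $\Qb$.

Enlarge $k$ to a Galois extension of $\Q$ containing $K$ and $\mu_{2Q}$, such that:
\begin{itemize}
\item Proposition \ref{prop:funct} applies to all pairs $V_s,V_{s'}$;
\item the $M_s$ are defined over $k$, both as filtered connections and as representations;
\item the characters $\det M_s$ of $\pi_1(C(\C))$ take values in $(k^*)^Q$.
\end{itemize}
Let $\mathfrak{S}$ be a finite set of rational primes. We take it so large that, away from $\mathfrak S$, the field $k$ is unramified, all earlier statements about almost all places hold, and the representations $M_s$ are integral and absolutely irreducible modulo every prime. All primes and places below lie outside $\mathfrak{S}$ unless we say otherwise.

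\para\label{par:chi} Let $\lambda:\Qb\to\Qb_\ell$, and let $k_\lambda$ be the corresponding completion of $k$. By Proposition \ref{prop:funct}, each $M_s$ is an $F$-isocrystal at every $v$. For $v\nmid\ell$ and $\iota|_k=\lambda|_k$ we have
\begin{equation}\label{eq:Mcomp}
M_s^\iota\cong(M_{\tau(s)})_\lambda ,
\end{equation}
with $\tau$ as in \eqref{eq:tau}. So every $(M_s)_\lambda$ comes from a Weil sheaf on $C_{\F_v}$, for all $v\nmid\ell$.

The isomorphism class of $(M_s)_\lambda$ is therefore fixed by the decomposition groups at all these places, and hence by $\Gal(\Qb/k)$. By Schur's lemma it extends uniquely to a projective representation
\[\pi_1(C_k)\longrightarrow\mathrm{PGL}_R(k_\lambda),\]
which is unramified at these places. The image normalizes the order generated by the geometric monodromy. That order is the full matrix ring over the integers of $k_\lambda$. So every element of the image has a lift with unit determinant.

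Modulo $Q$-th powers, the determinant is well defined, and it is trivial on the geometric fundamental group. We obtain characters
\[\chi_{\lambda,s}:\Gal(\Qb/k)\longrightarrow k_\lambda^*/(k_\lambda^*)^Q,\]
unramified away from $\mathfrak{S}$ and $\ell$.

\para For $y\in C(\F_v)$, let $\Phi_y$ be the linear Frobenius of the $F$-isocrystal $M_s$ at $y$. By Deligne's theorem \cite{Del}, applied to a companion normalized to weight $0$,
\[\sum_y|\Tr\Phi_y|^2=|\F_v|+O(|\F_v|^{1/2}),\]
with a constant depending only on $C$ and $R$. After enlarging $\mathfrak{S}$, we can choose $y$ with $\Tr\Phi_y\neq0$. Put
\[\theta_{v,s}=\det(\Phi_y)/\Tr(\Phi_y)^R .\]
This number is unchanged when the Frobenius structure is rescaled.

Finally, fix a place $v'$ of degree one, and let $*$ be the action of \ref{par:star}.

\begin{Proposition}\label{prop:theta}
The numbers $\theta_{v,s}$ lie in $k^*$ and have the following properties, where $v$ has degree $f$ over $p$.
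\begin{itemize}
\item[(1)] For each $\lambda$ with $\ell\neq p$ there is a permutation $\tau$ of $\Sigma$ such that, for all $s$, the class of $\lambda(\theta_{v,s})$ is $\chi_{\lambda,\tau(s)}(\Frob_v)$.
\item[(2)] $\ord_w\theta_{v,s}\equiv0\bmod Q$ for all places $w\nmid p$ outside $\mathfrak S$.
\item[(3)] If $p\equiv1\bmod N$, then $\ord_v\theta_{v,s}\equiv\sum_{j=0}^{f-1}h(\pi_v^j s)\bmod Q$.
\item[(4)] For $\sigma\in\Gal(k/\Q(\mu_N))$ we have $\ord_{v'}(\sigma\theta_{v',s})\equiv h(\sigma*s)\bmod Q$.
\end{itemize}
\end{Proposition}

\begin{proof}
The number $\theta_{v,s}$ is algebraic by \ref{par:comp}. By \eqref{eq:Mcomp}, $\iota(\theta_{v,s})$ is the value of $\det/\Tr^R$ on a Frobenius element in the projective representation attached to $(M_{\tau(s)})_\lambda$. If $\ell$ splits completely in $k$, this value lies in $\Q_\ell$ for every $\iota$. Thus almost every prime which splits completely in $k$ also splits completely in $\Q(\theta_{v,s})$. So $\theta_{v,s}\in k$. Statements (1) and (2) now follow from \ref{par:chi}.

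If $p\equiv1\bmod N$, Proposition \ref{prop:funct}(1) gives $F_v^*M_s\cong M_{\pi_v(s)}$ over $k_v$. Normalize these isomorphisms as in Lemma \ref{lem:katz}(1), and let $\Phi_y$ be the composite of $f$ of them. Its determinant has valuation $\sum_jh(\pi_v^js)$, and its trace lies in $k_v$. This proves (3).

For (4), extend $\sigma$ to $\Qb$. Apply \eqref{eq:Mcomp} at $v'$ to two isomorphisms $\iota$ which differ by $\sigma$, with the same $\lambda$. Proposition \ref{prop:funct}(2) allows this, since $\sigma$ fixes $\mu_N$. We find that the Frobenius polynomials of $M_{\sigma*s}$ are, up to a constant twist, the $\sigma$-conjugates of those of $M_s$. So $\sigma\theta_{v',s}$ is a possible choice of $\theta_{v',\sigma*s}$, and (3) applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Part (2) is Lemma \ref{lem:star}. For part (1), let $\sigma\in\Gal(K/\Q)$. Since $N$ is unramified in $K$, we can lift $\sigma$ to $\varphi\in\Gal(k/\Q(\mu_N))$. Since $N>[K:\Q]$, we can choose $\varphi$ of order $f$ prime to $N$. By Chebotarev's theorem, a set of primes $p\neq p'$ of positive density have a place $v$ with Frobenius element $\varphi$. Fix such a place. Then $p\equiv1\bmod N$.

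Every ray class of $k$ contains infinitely many primes of degree one. So there are a place $v''$ of degree one, over a third prime $p''$, and an element $\alpha\in k^*$ with
\[(\alpha)=v\cdot(v')^{-1}\cdot(v'')^{-1},\]
such that $\alpha$ is a $Q$-th power in all completions above $\mathfrak{S}$. Let $k_1$ be obtained from $k$ by adjoining the $Q$-th roots of all conjugates of $\alpha$. For permutations $\tau',\tau''$ of $\Sigma$, put
\[u_s(\tau',\tau'')=\frac{\theta_{v,s}}{\theta_{v',\tau'(s)}\,\theta_{v'',\tau''(s)}}\in k^* .\]

Suppose that $\ell\notin\{p,p',p''\}$ splits completely in $k_1$, and let $\lambda:\Qb\to\Qb_\ell$. Then $\alpha$ is a local $Q$-th power at every place where a character $\chi_{\lambda,s}$ can ramify. The field $k$ has no real places. Artin reciprocity gives
\[\chi_{\lambda,s}(\Frob_v)=\chi_{\lambda,s}(\Frob_{v'})\,\chi_{\lambda,s}(\Frob_{v''})\quad\text{for all }s.\]
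By Proposition \ref{prop:theta}(1), there is a pair $(\tau',\tau'')$, depending on $\lambda$, such that all the $\lambda(u_s(\tau',\tau''))$ are $Q$-th powers in $\Q_\ell$.

We remove the dependence on $\lambda$. Let $k_2$ be obtained from $k_1$ by adjoining the $Q$-th roots of all the $u_s(\tau',\tau'')$, and let $A=\Gal(k_2/k_1)$. This is a finite abelian $N$-group. Let $A(\tau',\tau'')$ be the subgroup fixing the roots that belong to one pair. Every element of $A$ is the Frobenius of infinitely many primes of $k_1$ of degree one. So $A$ is the union of the $(|\Sigma|!)^2$ subgroups $A(\tau',\tau'')$. A proper subgroup has index at least $N>(|\Sigma|!)^2$. Hence one of these subgroups equals $A$.

Fix that pair. Every $u_s=u_s(\tau',\tau'')$ is then a $Q$-th power in $k_1$. By Kummer theory, for each $s$ there are integers $b_\eta$ with
\[u_s\equiv\prod_{\eta\in\Gal(k/\Q)}\eta(\alpha)^{b_\eta}\mod (k^*)^Q .\]
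Take the valuation at $\eta v'$, for $\eta\in\langle\varphi\rangle$. Parts (2) and (4) of Proposition \ref{prop:theta} give
\[b_\eta\equiv h(\eta^{-1}*\tau'(s))\pmod Q.\]
Now take the valuation at $v$, whose decomposition group is $\langle\varphi\rangle$. Parts (2) and (3) give
\[\sum_{j=0}^{f-1}h(\pi_v^js)\equiv\sum_{\eta\in\langle\varphi\rangle}b_\eta\equiv\sum_{j=0}^{f-1}h(\sigma^j*\tau'(s))\pmod Q .\]
By Theorem \ref{thm:hodge}, $h\equiv\gamma d+b$ with $\gamma\neq0$ in $\Z/Q$. Therefore
\[\sum_{j=0}^{f-1}d(\pi_v^js)\equiv\sum_{j=0}^{f-1}d(\sigma^j*\tau'(s))\pmod N .\]

Let $l,l'$ be the lengths of the two orbits, and let $e,e'$ be the sums of $d$ over them. Both lengths divide $f$, which is prime to $N$. So $N$ divides $el'-e'l$. This integer has absolute value at most $|\Sigma|^2\max d<N$, and hence it is zero. The two means are equal, and we take $\tau=\tau'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
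We may enlarge $k$. We may restrict to a curve whose fundamental group surjects onto that of $S$, shrink it, and pass to a finite \'etale cover. These operations preserve the unitary part and the infiniteness of its monodromy. If the pull-back of $U$ has non-zero $p$-curvature, then so does $U$. We may therefore assume that we are in the situation of \ref{par:setting}. If the monodromy group was already connected, the irreducible summands stay irreducible in this process.

Summands of rank one are now trivial. So $U$ has an irreducible summand of some rank $n\geq2$; for the second assertion of the theorem, let $n$ be the given rank. Unitary summands extend to $X$, since their local monodromy is both unitary and unipotent. Thus the set
\[\Sigma_0=\{s\in\Sigma: d(s)=0\}\]
is non-empty and consists of all the irreducible unitary summands of rank $n$.

By Theorem \ref{thm:rec}(2), there is $\sigma\in\Gal(\Qb/\Q)$ which does not preserve $\Sigma_0$. So fewer than $|\Sigma_0|$ elements of $\Sigma$ have a $\sigma$-orbit on which $d$ has mean zero. Let $v$ be one of the places given by Theorem \ref{thm:rec}(1) for this $\sigma$. Then fewer than $|\Sigma_0|$ elements have a $\pi_v$-orbit on which $d$ has mean zero. Hence $\pi_v$ does not preserve $\Sigma_0$, and there is $s\notin\Sigma_0$ with $\pi_v(s)\in\Sigma_0$. By Lemma \ref{lem:katz}(2), the unitary summand $V_{\pi_v(s)}$ has non-zero $p$-curvature at $v$.
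\end{proof}

\begin{thebibliography}{BBGN}

\bibitem[Abe]{Abe} T.~Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem[AE]{AbeEsn} T.~Abe, H.~Esnault, A Lefschetz theorem for overconvergent isocrystals with Frobenius structure, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).

\bibitem[AV]{AbdVen} A.~Abdurrahman, A.~Venkatesh, Symplectic Reidemeister torsion and symplectic $L$-functions, arXiv preprint (2023).

\bibitem[AGS]{Ale} A.~Alekseev, H.~Grosse, V.~Schomerus, Combinatorial quantization of the Hamiltonian Chern--Simons theory II, \emph{Comm. Math. Phys.} 174 (1996).

\bibitem[APW]{APW} H.~H.~Andersen, P.~Polo, K.~Wen, Representations of quantum algebras, \emph{Invent. Math.} 104 (1991); Injective modules for quantum algebras, \emph{Amer. J. Math.} 114 (1992).

\bibitem[And]{And} Y.~Andr\'e, Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork, in \emph{Geometric aspects of Dwork theory}, de Gruyter, 2004.

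\bibitem[AG]{ArkGai} S.~Arkhipov, D.~Gaitsgory, Another realization of the category of modules over the small quantum group, \emph{Adv. Math.} 173 (2003).

\bibitem[BBT]{BBT} B.~Bakker, Y.~Brunebarbe, J.~Tsimerman, The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms, arXiv:2408.16441.

\bibitem[BBGN]{BBGN} V.~Balaji, I.~Biswas, O.~Gabber, D.~S.~Nagaraj, Brauer obstruction for a universal vector bundle, \emph{C. R. Math. Acad. Sci. Paris} 345 (2007).

\bibitem[BBJ1]{BBJ1} D.~Ben-Zvi, A.~Brochier, D.~Jordan, Integrating quantum groups over surfaces, \emph{J. Topol.} 11 (2018).

\bibitem[BBJ2]{BBJ2} D.~Ben-Zvi, A.~Brochier, D.~Jordan, Quantum character varieties and braided module categories, \emph{Selecta Math.} 24 (2018).

\bibitem[BW]{BonWon} F.~Bonahon, H.~Wong, Representations of the Kauffman bracket skein algebra I, \emph{Invent. Math.} 204 (2016).

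\bibitem[BG]{BroGoo} K.~A.~Brown, K.~R.~Goodearl, Homological aspects of Noetherian PI Hopf algebras and irreducible modules of maximal dimension, \emph{J. Algebra} 198 (1997).

\bibitem[CD]{CatDet} F.~Catanese, M.~Dettweiler, Answer to a question by Fujita on variation of Hodge structures, \emph{Adv. Stud. Pure Math.} 74 (2017).

\bibitem[Cre]{Cre} R.~Crew, $F$-isocrystals and $p$-adic representations, \emph{Proc. Sympos. Pure Math.} 46 (1987).

\bibitem[Del]{Del} P.~Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980).

\bibitem[DI]{DelIll} P.~Deligne, L.~Illusie, Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, \emph{Invent. Math.} 89 (1987).

\bibitem[DN]{DreNar} J.-M.~Drezet, M.~S.~Narasimhan, Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques, \emph{Invent. Math.} 97 (1989).

\bibitem[DPS]{DPS} J.~Du, B.~Parshall, L.~Scott, Quantum Weyl reciprocity and tilting modules, \emph{Comm. Math. Phys.} 195 (1998).

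\bibitem[EG1]{EsnGro1} H.~Esnault, M.~Groechenig, Cohomologically rigid local systems and integrality, \emph{Selecta Math.} 24 (2018).

\bibitem[EG2]{EsnGro2} H.~Esnault, M.~Groechenig, Rigid connections and $F$-isocrystals, \emph{Acta Math.} 225 (2020).

\bibitem[EG3]{EsnGro3} H.~Esnault, M.~Groechenig, The Grothendieck--Katz conjecture for privileged local systems, arXiv:2606.16873.

\bibitem[Fal]{Fal} G.~Faltings, Stable $G$-bundles and projective connections, \emph{J. Algebraic Geom.} 2 (1993).

\bibitem[GJS]{GJS} I.~Ganev, D.~Jordan, P.~Safronov, The quantum Frobenius for character varieties and multiplicative quiver varieties, arXiv:1901.11450.

\bibitem[God]{God} P.~Godfard, Hodge structures on conformal blocks, arXiv preprint (2024).

\bibitem[Hab]{Hab} M.~Hablicsek, Hodge theorem for the logarithmic de Rham complex via derived intersections, arXiv preprint (2015).

\bibitem[H\"ar]{Har} M.~H\"arterich, Murphy bases of generalized Temperley--Lieb algebras, \emph{Arch. Math.} 72 (1999).

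\bibitem[Kato]{Kato} K.~Kato, Logarithmic structures of Fontaine--Illusie, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press, 1989.

\bibitem[Katz]{Kat} N.~Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), \emph{Invent. Math.} 18 (1972).

\bibitem[KM]{KatMes} N.~Katz, W.~Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, \emph{Invent. Math.} 23 (1974).

\bibitem[Ked1]{Ked1} K.~S.~Kedlaya, Semistable reduction for overconvergent $F$-isocrystals I, \emph{Compos. Math.} 143 (2007).

\bibitem[Ked2]{Ked2} K.~S.~Kedlaya, \'Etale and crystalline companions, I, \emph{\'Epijournal G\'eom. Alg\'ebrique} 6 (2022).

\bibitem[Kha]{Kha} C.~Khare, Compatible systems of mod $p$ Galois representations and Hecke characters, \emph{Math. Res. Lett.} 10 (2003).

\bibitem[Kos]{Kos} T.~Koshikawa, Overconvergent unit-root $F$-isocrystals and isotriviality, \emph{Math. Res. Lett.} 24 (2017).

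\bibitem[Moc]{Moc} T.~Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II, \emph{Mem. Amer. Math. Soc.} 185 (2007).

\bibitem[OV]{OguVol} A.~Ogus, V.~Vologodsky, Nonabelian Hodge theory in characteristic $p$, \emph{Publ. Math. IH\'ES} 106 (2007).

\bibitem[Sai]{Sai} T.~Saito, The second Stiefel--Whitney classes of $\ell$-adic representations of cohomology, \emph{J. Reine Angew. Math.} 681 (2013).

\bibitem[Sim]{Sim} C.~Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990); Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} 75 (1992).

\end{thebibliography}

\end{document}
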